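# A quantitative inverse theorem for the Gowers norms in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the inverse theorem for the $U^{k+1}(\mathbb F_p^n)$ norm for every prime $p$ and every $k$, with a bound given by a tower of exponentials of bounded height. The main step solves a problem of Milićević: a multilinear form that correlates with the derivatives of a bounded function is close, in Naslund's partition rank, to the derivative of a non-classical polynomial. We also prove Tidor's conjecture on approximately symmetric forms for all odd primes, with polynomial bounds.

## 1. Introduction

Let $V=\mathbb F_p^n$, $e(t)=e^{2\pi it}$ and $\chi(a)=e(a/p)$. All complex-valued functions below have modulus at most $1$. Put $\Delta_hf(x)=f(x+h)\overline{f(x)}$. A *form* of order $k$ is a multilinear map $\alpha:V^k\to\mathbb F_p$. Define
$$\langle f;\alpha\rangle=\mathbb E_{x,h_1,\dots,h_k}\,\Delta_{h_1}\cdots\Delta_{h_k}f(x)\,\chi(-\alpha(h_1,\dots,h_k)).$$
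Then $\|f\|_{U^k}^{2^k}=\langle f;0\rangle$ and $\operatorname{bias}\alpha=\langle1;\alpha\rangle$. A *(non-classical) polynomial* of degree at most $k$ is a map $P:V\to\mathbb R/\mathbb Z$ whose $(k+1)$-fold additive differences vanish. We write $d^kP(h_1,\dots,h_k)$ for its $k$-fold difference.

The *partition rank* $\operatorname{prank}\alpha$, introduced by Naslund [N], is the least number of products $\beta(x_I)\gamma(x_{[k]\setminus I})$ of forms, with $\emptyset\ne I\subsetneq[k]$, that sum to $\alpha$.

### Previous results

The inverse theorem says that a function with large $U^{k+1}$ norm correlates with $e(P)$ for some $P$ of degree at most $k$. It was proved without effective bounds by Bergelson, Tao and Ziegler in high characteristic [BTZ, TZ1], and by Tao and Ziegler in general [TZ2]. The known quantitative results are as follows.

- For $U^3$, bounds go back to Green and Tao [GT] and Samorodnitsky [Sam].
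- For $p>k$, Gowers and Milićević [GM] obtained a tower of bounded height. Milićević [M5] recently obtained quasipolynomial bounds in high characteristic.
- For $U^4$, Tidor [Ti] obtained bounds in low characteristic. See [M4, U] for quasipolynomial and polynomial bounds for this norm.
- For $U^5(\mathbb F_2^n)$ and $U^6(\mathbb F_2^n)$, Milićević [M3] obtained a tower of bounded height.

To my knowledge, there was no prime for which a bound was known for all $k$.

### New results

Write $\exp^{(C)}$ for the $C$-fold iterated exponential. In the following theorems, $C$ depends only on $k$ and $p$, and $0<c\le1/2$.

**Theorem 1.** Let $p$ be any prime and $k\ge1$. If $\|f\|_{U^{k+1}(\mathbb F_p^n)}\ge c$, then there is a non-classical polynomial $P$ of degree at most $k$ with
$$|\mathbb E_x f(x)e(-P(x))|\ge 1/\exp^{(C)}(1/c).$$

If $\alpha$ is symmetric in its first $p$ arguments, then
$$\phi\alpha(x,z_1,\dots,z_{k-p})=\alpha(x,\dots,x,z_1,\dots,z_{k-p})$$
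is again multilinear. A symmetric form $\sigma$ is *strongly symmetric* if $k\le p$ or $\phi\sigma$ is symmetric. The next theorem solves [M3, Problem 4].

**Theorem 2.** Let $p$ be any prime and let $\alpha$ have order $k\geq2$. If $\langle f;\alpha\rangle\ge c$, then $\operatorname{prank}(\alpha-\sigma)\le\exp^{(C)}(1/c)$ for some strongly symmetric $\sigma$.

**Theorem 3.** Let $p$ be odd and $k,r\ge2$. If $\operatorname{prank}(\alpha-\alpha\circ\pi)\le r$ for every $\pi\in S_k$, then $\operatorname{prank}(\alpha-\sigma)\le r^C$ for some symmetric $\sigma$.

Theorem 3 proves a conjecture of Tidor [Ti] for odd $p$. The conjecture is false for $p=2$, $k=4$ [M2].

The towers in Theorems 1 and 2 come only from the theorem of [GM] quoted as (A) below. Every other step is polynomial in $\log(1/c)$. Thus quasipolynomial bounds in (A) give quasipolynomial bounds in Theorem 1.

### Method

We use two features of partition rank. First, a form of small partition rank vanishes wherever a few forms of lower order vanish. Second, a sum of products over nontrivial set partitions, such as Naslund's distinctness indicator, has small partition rank even when its slice rank is large.

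By the first feature, an approximately symmetric form is exactly symmetric on tuples that satisfy a few equations. We remove these equations by induction on the number of subtuples that violate them. At each step we correct the form by sums over set partitions (Sections 3 and 4). Two obstructions remain, one for $p=2$ and one to strong symmetry. We exclude them using $f$ (Sections 5 and 6).

## 2. Preliminaries

We use the following known results.

**(A)** ([GM]; see [M3, Theorem 2].) For every $p$ and $k$ there is an increasing function $\Phi(r)\le\exp^{(O_{k,p}(1))}(r)$ with the following property. If $s\le k$, $r\geq 2$ and $\|f\|_{U^{s+1}(V)}\ge e^{-r}$, then $\langle f;\alpha\rangle\ge e^{-\Phi(r)}$ for some form $\alpha$ of order $s$.

**(B)** ([L]; [J, M1].) We have $\operatorname{bias}\alpha\ge p^{-\operatorname{prank}\alpha}$. Conversely, $\operatorname{prank}\alpha$ is at most a polynomial in $\log(1/\operatorname{bias}\alpha)$, depending only on $p$ and the order.

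**(C)** ([Ti, Proposition 3.5].) If $\sigma$ is strongly symmetric of order $s$, then $\sigma/p=d^sP$ for a polynomial $P$ of degree at most $s$. Consequently $\langle f;\sigma\rangle=\|fe(-P)\|_{U^s}^{2^s}$.

**(D)** (Warning [W].) If polynomials over $\mathbb F_p$ whose degrees sum to $D$ have a common zero, their common zero set has density at least $p^{-D}$.

**(E)** (Sanders [San].) If $A\subset\mathbb F_2^n$ has density $\delta$, then $4A$ contains a subspace of codimension $O(\log^4(2/\delta))$.

**(F)** ([GT, Section 5], following Gowers.) Let $G$ be a finite abelian group and $\|g\|_{U^3(G)}\ge\eta$, where $\eta\le1/2$. There is a graph $\Gamma=\{(h,\xi_h):h\in H\}\subset G\times\widehat G$ such that $|H|\ge\eta^{O(1)}|G|$, each $\widehat{\Delta_hg}(\xi_h)$ is nonzero, and the iterated sumsets satisfy $|a\Gamma-b\Gamma|\le\eta^{-O(a+b)}|G|$.

We also use the *box inequality*. If $b_i$ does not depend on $x_i$, then
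$$\Big|\mathbb E\,K(x_1,\dots,x_s)\prod_{i=1}^s b_i\Big|^{2^s}\le\mathbb E_{x,h}\,\Delta^{(1)}_{h_1}\cdots\Delta^{(s)}_{h_s}K(x),$$
where $\Delta^{(i)}$ acts on $x_i$.

### Conventions

Implied constants may depend on $k$ and $p$. Each statement has a parameter $r\ge2$ that bounds the partition ranks, and the logarithms of the inverse correlations, in its hypotheses.

- A quantity is *bounded* if it is at most $\Psi(r)$, where $\Psi$ is a composition of $O(1)$ functions, each equal to $\Phi$ or to a polynomial depending only on $k,p$.
- A number $c>0$ is *large* if $\log(1/c)$ is bounded.
- Two forms are *close* if their difference has bounded partition rank. A form is *approximately symmetric* if it is close to all its permutations.
- A function $f$ *realizes* $\alpha$ if $\langle f;\alpha\rangle$ is large. We then call $\alpha$ *realized*.

Sections 3 and 4 do not use $\Phi$, so all bounds there are polynomial.

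Composing every argument of a form with a projection onto a subspace of codimension $q$ changes the form by partition rank at most $kq$. This operation preserves all the symmetry properties we consider. We may therefore pass freely to subspaces of bounded codimension.

The next two lemmas also hold on a finite abelian group $G$, for forms pulled back from $G/pG$.

**Lemma 4.**

1. If $f$ realizes $\alpha$, it realizes every form close to $\alpha$.
2. Suppose that $f_i$ realizes $\alpha_i$ for $O(1)$ forms of the same order, and let $\pi_i:G'\to G$ be homomorphisms. Then, for some shifts $t_i$, the function $\prod_if_i(\pi_ix+t_i)$ realizes $\sum_i\pi_i^*\alpha_i$.

*Proof.* We use a positivity argument in the spirit of [L]. Call $S(h_1,\dots,h_s)$ positive if it has nonnegative Fourier coefficients in each variable whenever the others are fixed. Positivity is preserved by products, pullbacks and averaging out a variable. Averaging one variable at a time gives
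$$\mathbb E\,S_1S_2\ge\mathbb ES_1\,\mathbb ES_2,\qquad\mathbb E\,\pi^*S\ge\mathbb ES.$$
The function $S_{f,\alpha}(h)=\mathbb E_x\Delta_{h_1}\cdots\Delta_{h_s}f(x)\chi(-\alpha(h))$ is positive, with mean $\langle f;\alpha\rangle$. Hence $\langle f;\alpha+\beta\rangle\ge\langle f;\alpha\rangle\operatorname{bias}\beta$, and (B) gives (1). The correlation in (2), averaged over the shifts, equals $\mathbb E\prod_i\pi_i^*S_{f_i,\alpha_i}\ge\prod_i\langle f_i;\alpha_i\rangle$. ∎

In particular, $\langle f;\alpha\rangle\geq 0$ always, and sums and restrictions of realized forms are realized. Strongly symmetric forms are realized by (C).

The next lemma is the symmetry argument of [GT, Sam]. A superscript $t$ exchanges the first two arguments.

**Lemma 5.** If $\beta$ is bilinear and $|\mathbb E\,b_1(u+v)b_2(u)b_3(v)\chi(\beta(u,v))|\ge c$, then $\operatorname{bias}(\beta-\beta^t)\ge c^8$. Consequently, realized forms are approximately symmetric.

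*Proof.* Apply Cauchy–Schwarz in $u$, doubling $v$ to $v,v'$, and substitute $u=w-v-v'$. For fixed $w$, the integrand is $\chi(\beta(v,v')-\beta(v',v))$ times a function of $v$ and a function of $v'$. The box inequality gives the first claim. For the second, fix $x$ and all but two of the $h_i$, apply the first claim, average, and use (B). ∎

**Lemma 6.** Let $k>p$.

1. If $\alpha$ has order $k$, is symmetric in its first $p$ arguments and has bounded partition rank, then $\phi\alpha$ has bounded partition rank.
2. Every strongly symmetric $\tau$ of order $k-p+1$ equals $\phi\sigma$ for some strongly symmetric $\sigma$.

*Proof.* (1) Write $\alpha=\sum_{i\le q}\beta_i\gamma_i$, where no $\beta_i$ involves the last argument. Identify the first $p$ arguments. By (D), the $\beta_i$ then vanish together with probability at least $p^{-kq}$. Hence $\operatorname{bias}\phi\alpha\ge p^{-kq}$, and (B) applies.

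(2) Define $\sigma$ on multisets of $k$ basis vectors. If some vector occurs at least $p$ times, delete $p-1$ copies of it and evaluate $\tau$. Otherwise use the value $0$. Strong symmetry of $\tau$ makes the choice of vector irrelevant. By multilinearity, $\phi\sigma=\tau$. ∎

We prove Theorems 1 and 2 together by induction on $k$, with the conclusions "large" and "close". Theorem 1 for $k=1$ is Fourier analysis. From now on $k\ge2$, and both theorems are assumed for smaller $k$.

**Lemma 7.** Suppose that $f$ realizes a form close to a strongly symmetric form $\sigma$ of order $k$. Then $|\mathbb Efe(-P)|$ is large for some $P$ of degree at most $k$ with $d^kP=\sigma/p$.

*Proof.* Apply Lemma 4(1), then (C), then Theorem 1 for $k-1$. ∎

By (A) and Lemma 7, the induction step reduces to Theorem 2.

## 3. Removing equations

### Colourings and matching sums

Colour the argument positions $[k]$. A form is *symmetric for the colouring* if it is invariant under colour-preserving permutations. It is *classical for the colouring* if it also vanishes whenever $p$ arguments of the same colour are equal. In Sections 3 and 4, *admissible* means either of these properties, fixed throughout. A form is admissible *on* $S\subset[k]$ if it is admissible as a function of $x_S$ whenever the other arguments are fixed.

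Let $2\le j<k$. A *label* is an admissible form of order $j$ with coloured arguments. Its *type* is its multiset of colours. Given a multiset $\mathbf g=\{g_1,\dots,g_m\}$ of labels and an admissible form $c$ of the complementary type, define the *matching sum*
$$[\mathbf g;c](x)=\sum g_1(x_{S_1})\cdots g_m(x_{S_m})\,c(x_Z).$$
The sum runs over unordered sets $\{(S_1,g_1),\dots,(S_m,g_m)\}$ in which the $S_l\subset[k]$ are disjoint and have the correct types, and $Z=[k]\setminus\bigcup S_l$. If $Z$ is empty, $c$ is a scalar. These sums are coloured versions of the concatenations and symmetric powers of [TZ2].

A matching sum has partition rank $O(1)$ and is symmetric for the colouring. It is classical if its factors are. To see this, suppose that $p$ positions of one colour carry equal vectors, and permute these positions cyclically. Orbits of $p$ terms contribute zero. In a fixed term the cycle permutes the disjoint sets $S_l$. Since $j\ge2$, the $p$ positions then lie in a single $S_l$ or in $Z$, so the term vanishes.

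### Lists and edges

A *list* is a finite tuple of vectors. It is *null* for a family of forms if each form vanishes on all choices of entries from distinct positions, in every order.

Fix $2\le j<k$ and a bounded family $\mathcal G$ of forms of order $j$. The *value* of $v\in V^j$ is the vector
$$\operatorname{val}(v)=(g(\pi v))_{g\in\mathcal G,\ \pi\in S_j}.$$
A *block* is a $j$-tuple with nonzero value. An *edge* of a list is a set of $j$ positions whose entries form a block.

A *class* $\mathcal L$ is the set of null lists of a bounded family of forms of orders less than $j$. To *refine* it is to add boundedly many such forms. Several lists are *orthogonal* if their concatenation belongs to $\mathcal L$ and each of its edges lies within one of the lists.

If $u\in\mathcal L$ has bounded length, the lists orthogonal to $u$ form a refinement of $\mathcal L$. Indeed, it suffices to add the forms obtained from the defining forms and from $\mathcal G$ by substituting entries of $u$ into some, but not all, arguments. There are polynomially many of these.

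**Lemma 8.** Let $N=O(1)$. After refining $\mathcal L$, there is a subspace $\Lambda$ containing the values of all blocks in $\mathcal L$, with the following property. Some list $u\in\mathcal L$ of orthogonal blocks splits into $N$ families, and the values of each family form a basis of $\Lambda$.

*Proof.* Choose blocks in rounds. Within a round, keep adding a block that is orthogonal to the concatenation of all earlier blocks and whose value lies outside the span of the values chosen in that round. End the round when this is impossible. Let $\Lambda_i$ be the span obtained in round $i$.

Every block orthogonal to the first $i$ rounds has value in $\Lambda_i$. Hence $\Lambda_{i+1}\subset\Lambda_i$. The dimensions are bounded, so $\Lambda_i=\dots=\Lambda_{i+N}$ for some bounded $i$. Refine to the lists orthogonal to the first $i$ rounds, and let $u$ consist of the next $N$ rounds. ∎

For $m\ge1$, call a form of order $k$ *$m$-small* if it vanishes on all lists of length $k$ in $\mathcal L$ with fewer than $m$ edges.

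**Lemma 9.** Let $F$ be $m$-small, let $x\in V^k$ have exactly $m$ edges, and let $S$ be one of them, with a chosen ordering. Suppose that $x$ and the blocks $D_1,\dots,D_q$ are orthogonal and that $\operatorname{val}(x_S)=\sum_i a_i\operatorname{val}(D_i)$. Then
$$F(x)=\sum_ia_iF(x[S\leftarrow D_i]),$$
where $x[S\leftarrow D_i]$ is $x$ with $x_S$ replaced by $D_i$. If $S$ meets another edge, then $F(x)=0$.

*Proof.* Multiply the first entry of each $D_i$ by $-a_i$, and add all the resulting tuples entrywise to $x_S$. Call the new list $y$. By multilinearity and orthogonality, $y\in\mathcal L$, $\operatorname{val}(y_S)=0$, and every other $j$-set keeps its value. Hence $F(y)=0$.

Expand $F(y)$. It contains $F(x)-\sum_i a_iF(x[S\leftarrow D_i])$. In every other term, the edges are edges of $x$ other than $S$, so that term vanishes. Finally, if $S$ meets another edge, each $x[S\leftarrow D_i]$ has fewer than $m$ edges. ∎

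A *pattern* $\mathbf S$ consists of $m$ disjoint $j$-sets $S_1,\dots,S_m\subset[k]$, each ordered by colour. We write $Z$ for the complement of their union. A list *has pattern* $\mathbf S$ if these sets are exactly its edges.

Apply Lemma 8 with $N=2m$. For $\lambda\in\Lambda$, let $s_i(\lambda)$ be the formal linear combination of blocks of the $i$th family that has value $\lambda$. For an $m$-small $F$ and an edge-free list $z$ orthogonal to $u$, put
$$F^{\mathbf S}(\lambda_1,\dots,\lambda_m;z)=F(s_1(\lambda_1),\dots,s_m(\lambda_m),z).\tag{1}$$
Here $s_l(\lambda_l)$ occupies $S_l$, the list $z$ occupies $Z$, and formal combinations are expanded linearly. Repeated use of Lemma 9 gives two facts.

- If $x$ is orthogonal to $u$ and has pattern $\mathbf S$, then $F(x)=F^{\mathbf S}(\operatorname{val}x_{S_1},\dots,\operatorname{val}x_{S_m};x_Z)$.
- Permuting the families $1,\dots,m$ does not change (1). Every such version equals the expression that uses the families $m+1,\dots,2m$.

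**Lemma 10.** Fix a colouring and a collection of pairs $(F,\mathbf S)$ in which $F$ is $m$-small and admissible on every $S_l$. There are boundedly many labels $g$, vectors $\lambda_g\in\Lambda$, and a refinement $\mathcal L'$ whose lists are orthogonal to $u$, such that:

1. the labels vanish on $j$-tuples in $\mathcal L'$ that have value zero;
2. every $m$-small form vanishes on lists in $\mathcal L'$ that have exactly $m$ edges, not pairwise disjoint;
3. for each pair $(F,\mathbf S)$ and each $x\in\mathcal L'$ with pattern $\mathbf S$,
$$F(x)=\sum_{g_1,\dots,g_m}g_1(x_{S_1})\cdots g_m(x_{S_m})\,F^{\mathbf S}(\lambda_{g_1},\dots,\lambda_{g_m};x_Z),$$
where $g_l$ runs over the labels of the same type as $S_l$.

*Proof.* Fix a type. Consider the linear functionals on $\Lambda$ obtained from the functions $F^{\mathbf S}$ by fixing $z$ and all arguments except one $\lambda_l$, where $S_l$ has this type. Choose from them a basis of their span.

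For each chosen functional, leave the arguments in $S_l$ free on the right of (1). This defines an admissible form $g$, which we take as a label. Denote the functional by $\varepsilon_g$. If $v$ is orthogonal to the corresponding list $(u,z)$, then $g(v)=\varepsilon_g(\operatorname{val}v)$. This follows from Lemma 9 if $v$ is a block, and from $m$-smallness otherwise.

Let $\mathcal L'$ consist of the lists orthogonal to $u$ and to each chosen $(u,z)$. Then part 1 holds, and part 2 follows from Lemma 9. For each type, choose vectors $\lambda_g$ dual to the functionals $\varepsilon_g$. A multilinear function whose one-variable restrictions lie in given spaces of functionals belongs to the tensor product of those spaces. Expanding $F^{\mathbf S}(\,\cdot\,;x_Z)$ in the chosen bases gives part 3. ∎

**Lemma 11.** Let $\delta$ be a function on the lists of length $k$ in $\mathcal L$ that have exactly $m$ edges, all disjoint. Suppose that $\delta$ is invariant under colour-preserving permutations. Suppose also that, on lists with any given pattern $\mathbf S$, it agrees with an $m$-small form $F_{\mathbf S}$ that is admissible on every $S_l$ and on $Z$.

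Then, on the refinement given by Lemma 10, a sum of boundedly many matching sums agrees with $\delta$ and vanishes on all other lists with at most $m$ edges.

*Proof.* Apply Lemma 10 to the pairs $(F_{\mathbf S},\mathbf S)$. For each multiset $\mathbf g$ that can label a pattern, choose one such labelled pattern and put
$$c_{\mathbf g}(z)=F_{\mathbf S}(s_1(\lambda_{g_1}),\dots,s_m(\lambda_{g_m}),z).$$
This is an admissible form in $z$. Any two labelled patterns with multiset $\mathbf g$ differ by a colour-preserving permutation. Since $\delta$ is invariant and (1) does not depend on the order of the families, each has coefficient $c_{\mathbf g}(x_Z)$ in Lemma 10(3). So $\sum_{\mathbf g}[\mathbf g;c_{\mathbf g}]$ agrees with $\delta$. By Lemma 10(1), it vanishes on lists without $m$ disjoint edges. ∎

**Proposition 12.** An admissible form $F$ of order $k$ and bounded partition rank is, on a subspace of bounded codimension, a sum of boundedly many matching sums.

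*Proof.* Take one factor from each term of a partition-rank decomposition. Then $F$ vanishes on the null lists of these factors. We treat $j=k-1,\dots,2$ in turn.

At stage $j$, the current form vanishes on the null lists of a bounded family of forms of orders at most $j$. Let $\mathcal G$ consist of those of order $j$, and let the rest define $\mathcal L$. The current form is then $1$-small. If it is $m$-small, apply Lemma 11 to it and subtract the resulting matching sums. By Lemma 10(2), the remainder is $(m+1)$-small for the refined class. After $\binom kj$ steps it vanishes on a whole class, which completes the stage.

At the end only linear equations remain. There are $O(1)$ steps in total, each with polynomial loss. ∎

## 4. Gluing partial symmetries

Let $\alpha$ be approximately symmetric. Call a colouring *good* if $\alpha$ is close to a form that is admissible for it. If $X$ is a colour class of $\mu$ and $\emptyset\ne A\subsetneq X$, let $\mu_A$ be the colouring that gives $A$ a new colour.

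**Proposition 13.** Suppose that $|X|\ge3$ and every $\mu_A$ is good. Then $\alpha$ is close to a form that is symmetric for $\mu$ and admissible for every $\mu_A$.

*Proof.* A *system* is a family $(\omega_A)_{\emptyset\ne A\subsetneq X}$ such that $\omega_A$ is admissible for $\mu_A$ and $\omega_{\pi A}(\pi x)=\omega_A(x)$ for every permutation $\pi$ preserving $\mu$. Choose a form close to $\alpha$ for one $A$ of each size, and permute it. This gives a system whose members are all close to $\alpha$.

Write $\partial\omega=(\omega_A-\omega_B)_{A,B}$. It suffices to make $\partial\omega$ vanish on a subspace of bounded codimension by subtracting systems of bounded partition rank. The common value of the $\omega_A$ is then the required form.

Initially $\partial\omega$ vanishes on the null lists of boundedly many forms of orders less than $k$. We use the same induction on $j$ and $m$ as in Proposition 12. So suppose that the components of $\partial\omega$ are $m$-small. We make them $(m+1)$-small in three steps, each of which refines the class and preserves $m$-smallness. Say that $A$ *cuts* $S$ if $\emptyset\ne A\cap S\ne X\cap S$.

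**Step 1: sets that cut no edge.** Apply Lemma 10, with colouring $\mu$, to all pairs $(\omega_A-\omega_B,\mathbf S)$ in which neither $A$ nor $B$ cuts any $S_l$. Order the labels. Put
$$C_A(x)=\sum g_1(x_{S_1})\cdots g_m(x_{S_m})\;\omega_A(s_1(\lambda_{g_1}),\dots,s_m(\lambda_{g_m}),x_Z).$$
The sum is over unordered labelled patterns in which $A$ cuts no $S_l$. In each term, number the sets so that the labels are nondecreasing and, among equal labels, the sets meeting $A$ come first. Any remaining ambiguity is a symmetry of $\omega_A$. Each $C_A$ is a sum of boundedly many matching sums for $\mu_A$, and $(C_A)$ is a system.

We claim that, when $x$ belongs to the refined class and has pattern $\mathbf S$, the numbering among equal labels does not matter at all. Let $y$ be the formal list inserted into $\omega_A$, and let $\tau$ be the involution that exchanges two equally labelled sets in order. Because $|X|\ge3$, an orbit $B$ of $\tau$ in $X$ is a nonempty proper subset of $X$. We have $\omega_B(\tau y)=\omega_B(y)$. We also have
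$$(\omega_A-\omega_B)(\tau y)=(\omega_A-\omega_B)(y),$$
since (1) does not depend on the order of the families. Thus $\omega_A(\tau y)=\omega_A(y)$, which proves the claim.

We may therefore use the same numbering for all $A$. Lemma 10(3) now gives $C_A(x)-C_B(x)=\omega_A(x)-\omega_B(x)$ whenever $A$ and $B$ cut no edge. Subtract $(C_A)$.

On a list with $m$ disjoint edges, all $\omega_A$ for which $A$ cuts no edge now have a common value $\rho(x)$. Such an $A$ exists unless an edge contains $X$. On lists with $m$ edges that are not pairwise disjoint, $\partial\omega=0$ by Lemma 10.

**Step 2: all sets, when no edge contains $X$.** Fix $A$. On lists with $m$ disjoint edges, let $\delta=0$ if an edge contains $X$, and let $\delta=\omega_A-\rho$ otherwise. This function is invariant for $\mu_A$.

If an edge contains $X$, or if no edge meets $X$, then $\delta=0$ on that pattern. Otherwise choose an edge $S$ that meets $X$. Then $\delta=\omega_A-\omega_{X\cap S}$ on that pattern. The set $X\cap S$ cuts neither an edge nor $Z$, so this form is admissible for $\mu_A$ on every edge and on $Z$.

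Lemma 11 therefore applies. Subtract the resulting form from $\omega_A$, and subtract its permutations from the members indexed by the other sets of size $|A|$. This does not change $\rho$. Repeat for each size. Among lists with at most $m$ edges, $\partial\omega$ can now be nonzero only when there are $m$ disjoint edges and one of them contains $X$.

**Step 3: an edge contains $X$.** Apply Lemma 8 with a single family $u$, and let $s(\lambda)$ be the associated formal combination of blocks. Fix a $j$-set $S\supset X$. For a list $y$ indexed by $[k]\setminus S$, define the linear map
$$T_y(\lambda)=\partial\omega(s(\lambda),y).$$
Consider the lists $y$ that are orthogonal to $u$ and have $m-1$ edges. Choose $y_1,\dots,y_q$ among them so that the $T_{y_i}$ form a basis for the span of the corresponding maps. The number $q$ is bounded. Apply linear functionals dual to this basis to $T_y$, and call the results $F_i(y)$. Each $F_i$ is an admissible form. It vanishes on lists orthogonal to $u$ that have fewer than $m-1$ edges.

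Put $\theta_{i,A}(v)=\omega_A(v,y_i)$. Refine to the lists orthogonal to $u$ and to each $(u,y_i)$. On this class, Lemma 9 and $m$-smallness give $\partial\theta_i(v)=T_{y_i}(\operatorname{val}v)$. Subtract the system
$$C_A=\sum_i[\theta_{i,A};F_i],$$
summed also over one $S\supset X$ of each type.

Suppose that $x$ has at most $m$ edges. A set $S$ contributes to $\partial C(x)$ only if it is an edge and there are $m-1$ edges disjoint from it. At most one $S\supset X$ has this property. Its contribution is $T_{x_{[k]\setminus S}}(\operatorname{val}x_S)$, which equals $\partial\omega(x)$ by Lemma 9. This removes the remaining defects and creates no new ones. ∎

**Proof of Theorem 3.** Let admissible mean symmetric. We show by downward induction on the number of colours that every colouring is good. This is trivial for $k$ colours. If some class has size at least three, use Proposition 13. Otherwise split a class of size two, take the form supplied by induction, and average it over the transposition of that class. The colouring with one colour gives the theorem. ∎

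## 5. Classical forms

In this section admissible means classical. We first treat colour classes of size two when $p=2$. For a label $g$, write $\gamma(g)=[\{g,g\};1]$, a form of twice its order.

**Lemma 14.** Let $p=2$. Suppose that all classes of $\mu$ have size at most two and that $X=\{1,2\}$ is a class. Let $\psi$ be classical for $\mu_{\{1\}}$, with $\psi+\psi^t$ of bounded partition rank. On a subspace of bounded codimension, we can replace $\psi$ by a close form, still classical for $\mu_{\{1\}}$, so that one of the following holds:

1. $\psi=\psi^t$;
2. all classes have size two, $k=2j\ge4$, and $\psi+\psi^t=\gamma(g)$ for a form $g$ with one argument of each colour.

If $g$ has bounded partition rank, we can achieve (1).

*Proof.* The form $\Omega=\psi+\psi^t$ is classical for $\mu$. Decompose it by Proposition 12. Call $F$ *removable* if $F=\eta+\eta^t$, where $\eta$ has bounded partition rank and is classical for $\mu_{\{1\}}$. There are three kinds of matching sum.

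- Both $X$-arguments belong to one factor $F(y,y',b)$. This factor is alternating in $y,y'$. Replacing it by $\sum_{a<a'}y_ay'_{a'}F(e_a,e_{a'},b)$ shows that the sum is removable.
- They belong to different factors that are not two copies of one label. Keeping only the terms in which position $1$ belongs to the first of these factors shows that the sum is removable.
- They belong to two copies of a label $g$. Combine these copies into one factor $\gamma(g)$. If any arguments remain outside this factor, we are in the first case.

Thus only terms $\gamma(g)$ as in (2) remain. The form $\gamma(g+g')+\gamma(g)+\gamma(g')$ is of the second kind, so these terms can be combined into one.

For the last claim, it suffices by the same identity to show that $\gamma(g'g'')=0$ for a nontrivial product $g'g''$. Let $g'$ contain the $X$-argument. Then $\gamma(g'g'')$ has the factor $\sum g''(b)g''(b')$, summed over ordered ways to divide each relevant pair of arguments between $b$ and $b'$. Its terms cancel in pairs. ∎

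To exclude the remaining obstruction, we need subspaces on which other forms have few nonzero entries. Let $g$ be a form of order $j\ge2$ over $\mathbb F_2$, and give its $i$th argument the *sort* $i$. Let $\mathcal T\ni g$ be a set of $O(1)$ forms of orders at most $2j$, each of whose arguments is assigned a sort in $[j]$.

Given tuples $D_l=(D_{l,1},\dots,D_{l,j})$, consider evaluations of forms in $\mathcal T$ in which each argument of sort $i$ is some $D_{l,i}$, with repetitions allowed. An index $l$ is *complete* in an evaluation if it occurs with all $j$ sorts.

**Lemma 15.** For $L\ge2$ there is $N=L^{O(1)}$ with the following property. If $\operatorname{bias}g\le2^{-N}$, there are $D_1,\dots,D_L$ with $g(D_l)=1$ such that, in every nonzero evaluation, both the smallest and the largest index are complete.

The same conclusion holds for the diagonal form $g=\sum_a\prod_ix_{i,a}$ on $\mathbb F_2^N$. In that case the tuples $D_l$ can be supported on disjoint sets of coordinates.

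*Proof.* First we choose $M$ tuples successively so that the condition on the largest index holds. Given the earlier tuples, this imposes $O(M^{2j})$ equations on $D_l$. Each has degree at most $2j$, vanishes at zero, and omits some $D_{l,i}$. By (D), their solution set $Y$ has density at least $2^{-O(M^{2j})}$. The box inequality gives
$$|\mathbb E(-1)^g1_Y|\le(\operatorname{bias}g)^{1/2^j}.$$
So $g=1$ somewhere on $Y$, provided that $\operatorname{bias}g\le2^{-CM^{2j}}$ for a suitable constant $C$.

The same argument lets us choose $D_l$ inside any prescribed product of subspaces on which $g$ has this small a bias. A diagonal form on $q$ coordinates has bias $(1-2^{1-j})^q$. In the diagonal case we can therefore use disjoint sets of coordinates.

On the chosen tuples, $g$ is diagonal. Take $M=Lq$, with $q$ a sufficiently large multiple of $L^{2j}$, and divide the tuples into $L$ consecutive groups. Repeat the construction in the order $l=L,\dots,1$, choosing the new $D_{l,i}$ in the span of the vectors of sort $i$ in group $l$. This gives the condition on the smallest index. The condition on the largest index is preserved, as we see by expanding each evaluation in the old vectors. ∎

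**Proposition 16.** Let $p=2$ and $k=2j\ge4$. Suppose that $\alpha$ is realized and that every colouring with $j+1$ colours is good. Suppose that $\psi$ is close to $\alpha$ and satisfies Lemma 14(2). Then $g$ has bounded partition rank.

*Proof.* **Step 1: a correlating polynomial.** Write elements of $V^{j+1}$ as $(u,v,b)$, where $b=(b_2,\dots,b_j)$. For nonempty $I\subset[j+1]$, let $\pi_I$ be the sum of the coordinates in $I$. Inclusion–exclusion gives
$$\beta(h_1,\dots,h_k):=\sum_I\pi_I^*\alpha(h_1,\dots,h_k)=\sum_\nu\alpha(h_1^{\nu(1)},\dots,h_k^{\nu(k)}),$$
where $\nu$ runs over surjections $[k]\to[j+1]$ and superscripts denote coordinates.

In the term indexed by $\nu$, replace $\alpha$ by a close form $\alpha_\nu$ that is classical for the colouring $\nu$. Choose one such form for each vector of colour multiplicities, and obtain the others by permutation. Use $\psi$ for the multiplicities $(1,1,2,\dots,2)$.

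The resulting form $\beta'$ is symmetric and close to $\beta$. It vanishes when $h_1=h_2$, because terms with $\nu(1)=\nu(2)$ vanish and the others cancel in pairs. Hence $\beta'$ is strongly symmetric.

By Lemma 4, $\beta$ is realized by a function $\prod_If(\pi_I(\cdot)+t_I)$. Lemma 7 now gives a polynomial $P$ with $d^kP=\beta'/2$, a large number $c$, and functions $f_1,f_2,f_3$ such that
$$|\mathbb E\,f_1(u+v,b)f_2(u,b)f_3(v,b)\,e(P(u,v,b))|\ge c.\tag{2}$$

Keep $c$ fixed. Call an $\mathbb R/\mathbb Z$-valued function *split* if it satisfies (2) for some $f_1,f_2,f_3$. This property is preserved by the following operations.

- Adding a function of $(u,b)$, of $(v,b)$, or of $(u+v,b)$.
- Substituting $(u_0+\iota u,\ v_0+\iota v,\ b_0+\iota'b)$, for any linear maps $\iota,\iota'$ and suitable shifts. This follows by averaging over the shifts.
- On $(\mathbb F_2^L)^{j+1}$, adding a function of $w_l=(u_l,v_l,b_{2,l},\dots,b_{j,l})$ for a single $l$. This reduces to the first operation, by the integer identity $2u_lv_l=u_l+v_l-(u_l\oplus v_l)$ and the divisibility of $\mathbb R/\mathbb Z$.

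Let $Q(L,s)$ be the statement that some function
$$\tfrac12N_b(u,v)+R(u,v,b),\qquad\deg R\le s,$$
on $(\mathbb F_2^L)^{j+1}$ is split, where each $N_b$ is a bilinear form satisfying
$$N_b(e_l,e_{l'})+N_b(e_{l'},e_l)=\theta_l\theta_{l'}\qquad(l\ne l').\tag{3}$$
Here $\theta_l$ must be an $\mathbb F_2$-valued polynomial in $b_{2,l},\dots,b_{j,l}$ that equals their product plus terms of lower degree.

**Step 2: if $\operatorname{bias}g\le2^{-L^C}$, then $Q(L,2j-1)$ holds.** Apply Lemma 15 to $g$ and the forms $\alpha_\nu$. Arguments belonging to $u$ or $v$ have sort $1$, and those belonging to $b_i$ have sort $i$. Substitute $e_l\mapsto D_{l,1}$ in $u$ and $v$, and $e_l\mapsto D_{l,i}$ in $b_i$, with shifts that keep $P$ split.

Consider a nonzero value of the new $d^kP$ on basis vectors. It involves either a single index or exactly two complete indices. In the second case, surjectivity of $\nu$ forces one vector of sort $1$ to belong to $u$ and the other to $v$. Write the value as $M_{ll'}/2$, where $l$ is the index in $u$ and $l'$ is the index in $v$. Since $g$ is diagonal on the $D_l$,
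$$M_{ll'}+M_{l'l}=\gamma(g)(D_l,D_{l'})=1.$$
Put $\theta_l=\prod_{i=2}^jb_{i,l}$, and let $P_l(w_l)$ be the new $P$ with all other variables set to zero. Comparing $k$th differences on basis vectors gives
$$P=\tfrac12\sum_{l\ne l'}M_{ll'}\theta_l\theta_{l'}u_lv_{l'}+\sum_lP_l(w_l)+R,\qquad\deg R<2j.$$
Discarding the $P_l$ proves $Q(L,2j-1)$.

**Step 3: for $1\le s<2j$, $Q(L^C,s)$ implies $Q(L,s-1)$.** Regard $d^sR$ as an $\mathbb F_2$-valued form. Apply the diagonal case of Lemma 15 to its components, and substitute as in Step 2. Since $s<2j$, each nonzero evaluation involves only one index. The new $R$ is therefore a sum of functions of single $w_l$ and a polynomial of degree less than $s$. Discard those functions, together with the terms of $N_b$ produced by the shifts in $u$ and $v$.

The supports of the $D_l$ are disjoint, so (3) still holds, with the new $\theta_l$ equal to $\sum_aD_{l,1}(a)\theta_a$ after substitution. It depends only on the new variables $b_{2,l},\dots,b_{j,l}$. The coefficient of their product is $\sum_a\prod_iD_{l,i}(a)=1$. This proves $Q(L,s-1)$.

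**Step 4: $Q(L,0)$ implies that $L$ is bounded.** By (3), $N_b+N_b^t=\theta\theta^t+\operatorname{diag}\theta$. Its rank is at least $\#\{l:\theta_l=1\}-1$. For random $b$ the $\theta_l$ are independent, and each equals $1$ with probability at least $2^{1-j}$. Lemma 5 gives
$$c^8\le\mathbb E_b\,2^{-\operatorname{rank}(N_b+N_b^t)}\le2(1-2^{-j})^L.$$
So $L$ is bounded.

Steps 2–4 show that $\log(1/\operatorname{bias}g)$ is at most polynomial in $\log(1/c)$. Now apply (B). ∎

**Proposition 17.** Let $p$ be any prime and $k>p$. Suppose that $\alpha$ is approximately symmetric, is symmetric in its first $p$ arguments, and that $\phi\alpha$ has bounded partition rank. If $p=2$, suppose also that $\alpha$ is realized. Then $\alpha$ is close to a symmetric form $\sigma$ with $\phi\sigma=0$.

*Proof.* We show that every colouring $\mu$ is good, by downward induction on the number of colours. The case of $k$ colours is trivial. Otherwise let $X$ be a largest class. There is a form $\omega$, close to $\alpha$, that is symmetric for $\mu$ and classical for every $\mu_A$:

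- if $|X|\ge3$, use Proposition 13;
- if $|X|=2$ and $p$ is odd, average over the transposition;
- if $|X|=p=2$, use Lemma 14 and Proposition 16.

If $|X|\ne p$, then $\omega$ is already classical for $\mu$. If $|X|=p$, approximate symmetry lets us assume that $X=[p]$. Lemma 6(1), applied to $\omega-\alpha$, shows that $\eta=\phi\omega$ has bounded partition rank. Define
$$\eta^\sharp(x_1,\dots,x_p,z)=\sum_ax_{1,a}\cdots x_{p,a}\,\eta(e_a,z).$$
The operation $\eta\mapsto\eta^\sharp$ is linear and sends products to products, so it does not increase partition rank. The form $\eta^\sharp$ is symmetric in $X$, is classical in the other colours, and satisfies $\phi\eta^\sharp=\eta$. Hence $\omega-\eta^\sharp$ is classical for $\mu$ and close to $\alpha$. ∎

## 6. Proof of Theorem 2

Let $\alpha$ be realized. By Lemma 5 it is approximately symmetric.

### Characteristic two

Apply Lemma 14 with every class other than $\{1,2\}$ a singleton. Its second alternative cannot occur, so we may assume that $\alpha=\alpha^t$. This finishes the case $k=2$. Let $k\ge3$.

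Put $\alpha_s(h_1,h_3,\dots,h_k)=\alpha(h_1,s,h_3,\dots,h_k)$. Since $\langle f;\alpha\rangle=\mathbb E_s\langle\Delta_sf;\alpha_s\rangle$, the form $\alpha_s$ is realized for a set of $s$ of large density. By (E) and Lemma 4, we may pass to a subspace of bounded codimension on which $\alpha$ and every $\alpha_s$ are realized. Let $f$ realize $\alpha$ there.

For $h=(h_1,h_3,\dots,h_k)$, put $F_h=\Delta_{h_1}\Delta_{h_3}\cdots\Delta_{h_k}f$ and $\xi_h(s)=\alpha_s(h)$. We have $F_h(x+h_1)=\overline{F_h(x)}$ and $\xi_h(h_1)=\phi\alpha(h)$. Therefore
$$|\widehat{F_h}(\xi_h)|^2=(-1)^{\phi\alpha(h)}\,\widehat{F_h}(\xi_h)^2.$$
Averaging over $h$ gives
$$\langle f;\alpha\rangle=\mathbb E_s\big\langle f(\cdot)f(\cdot+s);\ \phi\alpha+\alpha_s\big\rangle.$$
Thus some $\phi\alpha+\alpha_s$ is realized. By Lemma 4, so is $\phi\alpha$.

By induction, $\phi\alpha$ is close to a strongly symmetric form. By Lemma 6(2), that form equals $\phi\sigma$ for a strongly symmetric $\sigma$. The form $\alpha-\sigma$ is realized and satisfies the hypotheses of Proposition 17. Hence $\alpha$ is close to a strongly symmetric form.

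### Odd characteristic

By Theorem 3 we may assume that $\alpha$ is symmetric. This finishes the case $k\le p$. For $k>p$, the next two lemmas complete the proof.

**Lemma 18.** Let $p$ be odd and $k>p$. If $\alpha$ is symmetric and realized, then $\phi\alpha$ is approximately symmetric.

*Proof.* The form $\phi\alpha$ is symmetric in all arguments after the first. It is therefore enough to bound the partition rank of $B=\phi\alpha-(\phi\alpha)^t$. Fixing the last $k-p-1$ arguments of $\alpha$ gives a realized form for a set of choices of large density. If the corresponding bilinear restrictions of $B$ have bounded rank, then $B$ has large bias and (B) applies. So we may assume that $\alpha$ has order $p+1$.

Now $B$ is alternating, say of rank $2L$. Restrict to a subspace $V=\mathbb F_p^L\times\mathbb F_p^L$ on which
$$B((x,y),(x',y'))=x\cdot y'-x'\cdot y.$$
We must bound $L$. Let $G=(\mathbb Z/p^2\mathbb Z)^L\times\mathbb F_p^L$, so that $G/pG=V$. On $G$ define
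$$P(x,y)=\frac1p\sum_l\binom{x_l}{p}y_l\pmod1.$$
Then $d^{p+1}P=\alpha_0/p$, where $\alpha_0=\sum_l\sum_{i=1}^{p+1}y_{i,l}\prod_{i'\ne i}x_{i',l}$ is a symmetric form on $V$.

Since $\phi\alpha_0((x,y),(x',y'))=x\cdot y'$, the form $\alpha_0-\alpha$ is strongly symmetric. Hence some function $f_0$ on $V$ realizes $\alpha_0$. The function $g=f_0e(-P)$ on $G$ has large $U^{p+1}(G)$ norm, and Lucas's theorem gives
$$g(x+pw,y)=g(x,y)\chi(-w\cdot y).\tag{4}$$

*Claim.* Let $3\le s\le p$. If a function $g$ satisfying (4) has large $U^{s+1}(G)$ norm, then some function satisfying (4) has large $U^s(G)$ norm.

Write $\mathcal C$ for complex conjugation. By Lemma 4, for suitable shifts the function
$$H(a_1,a_2,a_3)=\prod_{\emptyset\ne I\subset[3]}\mathcal C^{|I|-1}g\Big(t_I+\sum_{i\in I}a_i\Big)$$
has large $U^{s+1}(G^3)$ norm. When one $a_i$ is translated by an element of $pG$, the variable terms from (4) cancel in the alternating sum. So $H$ transforms under $(pG)^3$ by a fixed character. After division by an extension of this character to $G^3$, it descends to $V^3$.

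Since $s<k$, Theorem 1 gives a polynomial $R$ of degree at most $s$ on $V^3$ whose phase has large correlation with this function. Replace $a_3$ by a sum of $s-2$ independent variables and apply the box inequality in all $s$ variables. This removes the character and every factor with $I\ne[3]$. It follows that $g$ realizes the form $\beta$ on $V$ defined by
$$\beta(h_1,\dots,h_s)/p=d^sR\big((h_1,0,0),(0,h_2,0),(0,0,h_3),\dots,(0,0,h_s)\big).$$
By Lemma 5 and Theorem 3, $\beta$ is close to a symmetric form, which is strongly symmetric because $s\le p$. By Lemma 4 and (C), $ge(-R')$ has large $U^s(G)$ norm for some polynomial $R'$ on $V$. This function still satisfies (4), which proves the claim.

We may therefore assume that $\|g\|_{U^3(G)}$ is large. Take $\Gamma$ from (F), with $|\Gamma|=\delta|G|$ and $\delta$ large. Write $h=(h_x,h_y)$. Since $\widehat{\Delta_hg}(\xi_h)\ne0$, equation (4) forces $p\xi_h$ to be the character $(x,y)\mapsto\chi(-x\cdot h_y)$. In particular, $p\xi_h$ determines $h_y$.

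At least $\delta p^L$ elements $\gamma\in\Gamma$ have the same $h_x$. Fix one of them, $\gamma_0$. The corresponding elements $p\gamma-p\gamma_0$ are distinct and lie in $\{0\}\times\widehat G$. Since $\Gamma$ is a graph, its translates by these elements are disjoint. Hence
$$|(p+1)\Gamma-p\Gamma|\ge\delta^2p^L|G|.$$
Comparison with (F) shows that $L$ is bounded. ∎

**Lemma 19.** Let $p$ be odd and let $\alpha$ be symmetric of order $k$. Suppose that $k\le p$ or that $\phi\alpha$ is approximately symmetric. Then $\alpha$ is close to a strongly symmetric form.

*Proof.* We use induction on $k$. The case $k\le p$ is trivial. Otherwise, Theorem 3 shows that $\tau=\phi\alpha$ is close to a symmetric form $\tau'$. We check that $\tau'$ satisfies the hypothesis of the lemma.

This is automatic unless $k\ge2p$. In that case $\tau$ is symmetric in its last $p$ arguments. Apply Lemma 6(1) to $\tau-\tau'$ in those arguments. Up to the order of its arguments, $\phi\tau'$ is then close to
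$$\eta(x,z,y)=\alpha(\underbrace{x,\dots,x}_p,z_1,\dots,z_{k-2p},\underbrace{y,\dots,y}_p).$$
The form $\eta$ is symmetric in $x,y$ and symmetric in the $z_i$. If $k>2p$, exchanging $x$ and $z_1$ changes it by bounded partition rank, by Lemma 6(1) applied to $\tau-\tau^t$ in its last $p$ arguments. Thus $\phi\tau'$ is approximately symmetric.

By induction and Lemma 6(2), $\tau$ is close to $\phi\sigma$ for a strongly symmetric $\sigma$. Apply Proposition 17 to $\alpha-\sigma$. ∎

This proves Theorem 2 for $k$. Theorem 1 for $k$ follows from (A) and Lemma 7, which completes the induction. With $r=O(\log(1/c))$, every bound used is a composition of $O_{k,p}(1)$ polynomials and copies of $\Phi$. This gives the stated estimates. ∎
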